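\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ql}{\bar{\Q}_\ell}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
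\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fkm}{\mathfrak{m}}
\def\hat{\widehat}
\def\lg{\langle}
\def\rg{\rangle}

\begin{document}
\title[The Scholze--Shin conjecture]{The Scholze--Shin conjecture on test functions at places of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Scholze and Shin which expresses the endoscopic transfers of the test functions $\phi_{\tau,h}$, defined by deformation spaces of $p$-divisible groups, through Langlands parameters. The result holds for all PEL data of types A and C in their setting, for all endoscopic groups, at every level and for every prime $p$. The parameters are those of Fargues and Scholze, formed on the endoscopic group. No endoscopic classification is used.

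The main step is a local-global compatibility theorem, with multiplicities, for the stable part of the cohomology of compact Shimura varieties of abelian type. As an application, the stabilized Lefschetz formula for PEL Shimura varieties with proper integral models takes its predicted form at places of bad reduction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Langlands--Kottwitz method determines the Galois action on the cohomology of a Shimura variety by counting points modulo $p$. At a place of bad reduction the points have to be counted with weights, and the problem is to describe these weights in terms of Langlands parameters. This paper solves the problem for PEL data of types A and C, in the form conjectured by Scholze and Shin, \cite{SS}. We start by recalling their conjecture.

Fix local EL or PEL data as in \cite{Sch}. They include a semisimple $\Q_p$-algebra $B$ which is split over its center $F$. In the PEL case there is an involution $\ast$ with $F/F^{\ast=1}$ unramified and a selfdual lattice, and all simple factors are of type A or C. The algebra $F$ may be arbitrarily ramified over $\Q_p$, and $p=2$ is allowed. The data determine a quasisplit group $\bG$ over $\Q_p$, a model of $\bG$ over $\Z_p$, and a conjugacy class of minuscule cocharacters $\mu$ with field of definition $E$. Let $\tau\in W_E$ act on the residue field as the geometric $p^r$-Frobenius, $r\geq 1$, and let $h\in C_c^\infty(\bG(\Z_p))$. Scholze defines
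\[
\phi_{\tau,h}\in C_c^\infty(\bG(\Q_{p^r}))
\]
by taking the trace of $\tau\times h$ on the cohomology of deformation spaces of $p$-divisible groups with level structure. For a Shimura variety with these local data and proper integral models, \cite[Thm 1.5]{SS} states that
\begin{equation}\label{e:SS}
\tr(\tau\times hf^p\,|\,H^\ast_\xi)=\sum_{(\bH,s,\eta)}\iota(\bG,\bH)\,ST^{\bH}_{\el}(f^{\bH,p}f^{\bH}_{\tau,h}f^{\bH}_\xi)\ .
\end{equation}
Here $f^{\bH}_{\tau,h}$ is the twisted endoscopic transfer of $\phi_{\tau,h}$ to $\bH(\Q_p)$. It is the one term in this formula whose spectral meaning is not given by its construction.

Let $(\bH,s,\eta)$ be an endoscopic triple for $\bG$ over $\Q_p$. Consider the function
\[
z_\tau^{\bH}:\varphi\longmapsto \tr\bigl(s^{-1}\tau\,\big|\,(r_{-\mu}\circ\eta\varphi|_{W_E})\,|\cdot|^{-\lg\rho,\mu\rg}\bigr)
\]
of a semisimple $L$-parameter $\varphi$ of $\bH$. By the work of Fargues and Scholze, \cite{FS}, it defines an element of the Bernstein center of $\bH(\Q_p)$. Our main result is Conjecture 7.2 of \cite{SS}.

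\begin{thm}\label{t:main}
For all local EL or PEL data as above, all endoscopic triples $(\bH,s,\eta)$, all $\tau$ and $h$, and any transfer $h^{\bH}$ of $h$, the function $z_\tau^{\bH}\ast h^{\bH}$ is a twisted endoscopic transfer of $\phi_{\tau,h}$.
\end{thm}

In particular, if $S\Theta$ is a stable virtual character of $\bH(\Q_p)$ whose constituents have Fargues--Scholze parameter $\varphi$, then
\[
S\Theta(f^{\bH}_{\tau,h})=z_\tau^{\bH}(\varphi)\,S\Theta(h^{\bH})\ .
\]
This is Conjecture 7.1 of \cite{SS}, for any local Langlands correspondence for $\bH$ which refines the one of \cite{FS}.

Scholze and Shin proved their conjecture for EL data, and when all data, including $h$, are unramified. Bertoloni Meli and Youcis, \cite{BMY}, studied unramified unitary groups and the trivial endoscopic triple by means of the endoscopic classification. Chi and Haines, \cite{CH}, treat an analogue for inner forms of $\GL_n$. Related statements are the averaging formula of \cite{BM} and the conjectures of Haines and Kottwitz in \cite{Hai}. The proof in the EL case starts from known Galois representations and their known local-global compatibility. For $\bG=\GSp_{2n}$ one would need this information for the spin representation, and for the spin and half-spin representations of all endoscopic groups.

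We note two global consequences.

\begin{cor}\label{c:trace}
For the PEL Shimura varieties with proper integral models of \cite[\S4]{SS}, and all $\xi$, $\tau$, $h$ and $f^p$,
\[
\tr(\tau\times hf^p\,|\,H^\ast_\xi)=\sum_{(\bH,s,\eta)}\iota(\bG,\bH)\,ST^{\bH}_{\el}\bigl(f^{\bH,p}\,(z_\tau^{\bH}\ast h^{\bH})\,f^{\bH}_\xi\bigr)\ .
\]
\end{cor}

The second one extends Theorem 1.1 of \cite{SS} to nonsplit places.

\begin{cor}\label{c:zeta}
Let $\Sh$ be a compact unitary group Shimura variety with trivial endoscopy, and $\fkp|p$ a place of its reflex field, as in \cite[\S5]{SS}. The prime $p$ need not be split. Then
\[
H^\ast_\xi=\sum_{\pi_f}a(\pi_f)\,\pi_f\otimes(r_{-\mu}\circ\varphi_{\pi_p}|_{W_{E_\fkp}})\,|\cdot|^{-\dim\Sh/2}
\]
as virtual representations of $\bG(\A_f^p)\times\bG(\Z_p)\times W_{E_\fkp}$, where $a(\pi_f)$ is as in \cite{SS} and $\varphi_{\pi_p}$ is the Fargues--Scholze parameter. For small $K\subset\bG(\A_f^p)\times\bG(\Z_p)$ it follows that
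\[
\zeta^{\mathrm{ss}}_\fkp(\Sh_K,s)=\prod_{\pi_f}L^{\mathrm{ss}}(s-\dim\Sh/2,\pi_p,r_{-\mu})^{a(\pi_f)\dim\pi_f^K}\ .
\]
\end{cor}

We now describe the proof. As in \cite{SS}, we globalize and apply the Chebotarev density theorem. The left side of \eqref{e:SS} is a continuous function on the global Galois group, and Theorem \ref{t:main} is known at unramified primes. It is therefore enough to show that, for suitable test functions, the stable trace of $z_\tau^{\bH}\ast f^{\bH}$ is also a continuous function of $\tau$ when $\tau$ runs through the Weil groups at varying primes. This reciprocity law concerns $\bH$ alone, and we derive it from auxiliary compact Shimura varieties.

To state the result about those, let $\bG$ be a reductive group over $\Q$ whose center has the same split rank over $\Q$ and over $\R$, and let $w$ be a prime. We call $f=f_wf^w\in C_c^\infty(\bG(\A_f))$ \emph{regular elliptic at $w$} if $f_w$ is supported on strongly regular elliptic elements. We call it \emph{stable at $w$} if in addition the orbital integrals of $f_w$ are constant on stable classes. For $f$ regular elliptic at $w$ and an algebraic representation $\xi$, put
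\begin{equation}\label{e:S}
S^{\bG}(f,\xi)=\mathrm{Tam}(\bG)\sum_\gamma \mathrm{vol}(A_{\bG}(\R)^\circ\backslash T_\gamma(\R))^{-1}\,SO_\gamma(f)\tr\xi(\gamma)\ .
\end{equation}
The sum runs over the strongly regular stable classes in $\bG(\Q)$ which are elliptic over $\R$. The centralizer $T_\gamma$ has its Tamagawa measure, and $\mathrm{Tam}$ denotes the Tamagawa number. Finally, let $z_{\mu,\tau}$ be the function $\varphi\mapsto\tr(\varphi(\tau)|r_{-\mu})\,|\tau|^{-\lg\rho,\mu\rg}$.

\begin{thm}\label{t:stable}
Let $(\bG,X)$ be a Shimura datum of abelian type, with $\bG$ as above and $\bG^{\mathrm{ad}}$ anisotropic, and let $f$ be stable at $w$. Then for every place $\fkp\nmid\ell w$ of the reflex field $E$ and every $\tau\in W_{E_\fkp}$,
\[
\tr(\tau\times f\,|\,H^\ast_\xi)=S^{\bG}(z_{\mu,\tau}\ast f,\xi)\ .
\]
\end{thm}

There is no condition here on the group or the test function at $\fkp$. The proof starts from the Igusa stacks of Daniels, van Hoften, Kim and Zhang, \cite{DHKZ}. They show that the constituents of the Weil group action occur in $r_{-\mu}\circ\varphi_{\pi_p}$, and they obtain the multiplicities under further hypotheses. To get the multiplicities in general, we test on the elliptic parts of all Jacquet modules. The Schubert cells of the flag variety filter a Jacquet module, and the graded pieces come from Hecke operators for the Levi subgroup. A positivity argument reduces the trace of $\tau$ on each piece to the case $\tau=1$, and this case is a count of special points.

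Several of these ideas have predecessors. Stability is detected by Hecke operators on $\Bun_G$ in \cite{Fu}, \cite{KV} and \cite{Han}. The compatibility of Hecke operators with constant terms is announced in \cite{HHS}; we prove the easy minuscule case. Neighborhoods of Schubert varieties are used in a similar way in \cite{BP}, and our Lefschetz formula is a variant of Mieda's, \cite{Mi}. Shimura varieties with one noncompact real factor were used for spin representations in \cite{KS}.

We do not treat the test functions which have since been defined for nonquasisplit groups or for data which are not of PEL type. All results are semisimple, and say nothing about monodromy operators.

The paper is organized as follows. Sections \ref{s:center}--\ref{s:schubert} are local and apply to any reductive group. Theorem \ref{t:stable} is proved in Section \ref{s:stable}, and the reciprocity law in Section \ref{s:reciprocity}. Section \ref{s:count} adapts \eqref{e:SS} to the noncompact moduli spaces that we need. Theorem \ref{t:main} is proved in Sections \ref{s:reductions} and \ref{s:proof}. The last section contains the corollaries and an answer to Question 7.5 of \cite{SS}.

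\section{The stable Bernstein center}\label{s:center}

Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\C$. We follow \cite{SS} for class field theory, transfer factors, measures and the sign of $\mu$. In particular, uniformizers correspond to geometric Frobenius elements.\footnote{The other normalization changes parameters by the Chevalley involution and replaces $r_{-\mu}$ by $r_\mu$. The class of cocharacters to which we apply Theorem \ref{t:stable} is closed under inversion, so the sign in that theorem plays no role later.} The absolute Galois group of the ground field is denoted $\Gamma$.

Let $G$ be a connected reductive group over $\Q_p$. Let $\cZ^{\st}(G)$ be the ring of regular functions on the variety of semisimple $L$-parameters, and let $\cZ(G)$ be the Bernstein center.

\begin{thm}\label{t:FS}
The construction of \cite{FS} gives a homomorphism $\cZ^{\st}(G)\to\cZ(G)$, and hence a parameter $\varphi_\pi$ for each irreducible representation $\pi$, with the following properties.
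\begin{enumerate}
\item[(i)] {\rm(\cite[Thm I.9.6]{FS})} It is given by class field theory for tori. It is compatible with products, twists by characters, central characters, normalized parabolic induction, and restriction along homomorphisms which induce an isomorphism of adjoint groups.
\item[(ii)] {\rm(\cite[Thm 1.1]{Han})} If the stable orbital integrals of $f$ vanish, so do those of $z\ast f$, for all $z\in\cZ^{\st}(G)$.
\end{enumerate}
\end{thm}

By (i), unramified representations get their Satake parameters, and the action of $\cZ^{\st}(G)$ commutes with constant terms and with the normalized Jacquet functors $r_P$. Suppose that $G\subset G'$ have the same derived group, and let $z'\in\cZ^{\st}(G')$ be the pullback of $z\in\cZ^{\st}(G)$. Then (i) shows that $z'$, as a distribution, is the pushforward of $z$. In particular,
\begin{equation}\label{e:restrict}
(z'\ast f')|_{G(\Q_p)}=z\ast(f'|_{G(\Q_p)})\ .
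\end{equation}
For a representation $V$ of $\hat G\rtimes W_E$ and $\tau\in W_E$, we write $z_{V,\tau}$ for the function $\varphi\mapsto\tr(\varphi(\tau)|V)$.

Let $R(G)$ be the Grothendieck group of representations of finite length. Let $\hat R(G)$ be the space of formal sums $\sum a_\pi\pi$ with $a_\pi\in\C$ which have finitely many terms in each Bernstein component. We regard these sums as invariant distributions, and call one \emph{stable} if it kills all functions with vanishing stable orbital integrals.

We will use the elliptic pairing. For irreducible $\pi,\pi'$ with the same character on the split center $A_G(\Q_p)$, let $\lg\pi,\pi'\rg$ be the Euler characteristic of their Ext groups in the category of representations with this character. Otherwise put $\lg\pi,\pi'\rg=0$. By \cite[III.4]{ScSt} this is the inner product of the characters over the elliptic set. So it is symmetric and positive semidefinite on $R(G)_\R$, and its radical consists of the virtual characters which vanish on the regular elliptic set. By \cite{Ka}, the radical is spanned by properly induced representations. The pairing extends bilinearly to $R(G)_\C\times\hat R(G)$. We call $x\in R(G)_\C$ \emph{elliptically stable} if its character is constant on each strongly regular elliptic stable class.

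\section{Hecke operators and elliptic characters}\label{s:hecke}

Let $M$ be a connected reductive group over $\Q_p$. We use the category $D_{\mathrm{lis}}(\Bun_M,\Ql)$ of \cite{FS}, with its strata $i_b$ and groups $M_b$, $b\in B(M)$. An object is ULA if and only if its stalks are admissible. It is compact if and only if it has finitely many nonzero stalks and these are compact, \cite[VII.7]{FS}. We call an object \emph{finite} if it has both properties; its stalks then have finite length. A representation $V$ of $\hat M\rtimes W_E$, on which $W_E$ acts through a finite quotient, gives a Hecke operator $T_V$ with an action of $W_E$. It preserves both properties and is adjoint to $T_{V^\vee}$, \cite[IX.2]{FS}.

If $A$ is ULA and $u\in\End(A)$, write $[u|i_b^\ast A]\in\hat R(M_b)$ for the distribution $f\mapsto\tr(uf|i_b^\ast A)$. If this equals $\sum_\pi a_{b,\pi}\pi$, then
\begin{equation}\label{e:devissage}
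[\tau u\,|\,i_1^\ast T_VA]=\sum_{b,\pi}a_{b,\pi}\,[\tau\,|\,i_1^\ast T_Vi_{b!}\pi]\ .
\end{equation}
Indeed, for compact open $K$ the functor $(i_1^\ast T_V-)^K$ is corepresented by a compact object. So it only sees finitely many strata, and finitely many Bernstein components on each, and \eqref{e:devissage} follows from the additivity of traces.

\begin{prop}\label{p:elliptic}
Assume that $Z(\hat M)^\Gamma$ acts on $V$ by a character. Let $A$ be ULA, let $u\in\End(A)$, and put $\Xi_\tau=[\tau u|i_1^\ast T_VA]$. Then for every elliptically stable $x\in R(M)_\C$ and $\tau\in W_E$,
\[
\dim V\cdot\lg x,\Xi_\tau\rg=\lg x,z_{V,\tau}\,\Xi_1\rg\ .
\]
\end{prop}

\begin{proof}
By \eqref{e:devissage} we may assume that $A=i_{b!}\pi$ with $\pi$ irreducible, and $u=1$. Finite objects have classes in $\mathsf K=\bigoplus_bR(M_b)_\R$. We give $\mathsf K$ the sum of the elliptic pairings over the basic $b$.

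\emph{Step 1: A formula for the pairing.} Let $Y=\Hom(X^\ast(M)^\Gamma,\Z)$. Each component of $\Bun_{\G_m}$ is the classifying stack of $\Q_p^\times$, so the valuation defines a $Y$-torsor on $\Bun_M$. Let $\cR$ be the associated local system with fiber $\Ql[Y]$. If $A,A'$ are finite, then $A\otimes\cR$ is compact, so $\RHom(A\otimes\cR,A')$ is finite-dimensional. We claim that $\lg A,A'\rg$ is the Euler characteristic of its summand on which $Y$ acts unipotently.

It suffices to take $A=i_{b!}\pi$. Let $M_b^1\subset M_b(\Q_p)$ be the common kernel of the unramified characters, and let $Y_b$ be the quotient. The complex in question is
\[
\RHom_{Y_b}\bigl(\Ql[Y],\RHom_{M_b^1}(\pi,i_b^!A')\bigr)\ ,
\]
and the inner term is finite-dimensional because $i_b^!A'$ is admissible. If $b$ is not basic, then $Y_b\to Y$ has a kernel of positive rank, and the Euler characteristic vanishes. If $b$ is basic, then $i_b^!=i_b^\ast$ and $Y_b$ has finite index in $Y$. For irreducible $\pi,\pi'$, the $Y_b$-unipotent part of $\RHom_{M_b^1}(\pi,\pi')$ computes the Ext groups in the definition of $\lg\pi,\pi'\rg$. This proves the claim.

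\emph{Step 2: Adjoints.} For an irreducible representation $\sigma$ of $W_E$, let $L_{V,\sigma}[A]\in\mathsf K$ be the multiplicity of $\sigma$ in the class of $T_VA$. The two pullbacks of the $Y$-torsor to the Hecke stack for $V$ differ by a $Y$-torsor on the base $\mathrm{Div}^1_E$. Hence $T_V(A\otimes\cR)$ is isomorphic to $T_VA\otimes\cR$, with the action of $W_E$ twisted by a homomorphism $W_E\to Y$. This twist does not change multiplicities on the $Y$-unipotent part. The adjunction between $T_V$ and $T_{V^\vee}$ now gives
\[
\lg L_{V,\sigma}[A],[A']\rg=\lg[A],L_{V^\vee,\sigma^\vee}[A']\rg\ .
\]
In particular these operators act on the quotient $\bar{\mathsf K}$ of $\mathsf K$ by the radical, on which the pairing is positive definite.

\emph{Step 3: Stable vectors.} Let $V'$ be a representation of $\hat M/Z(\hat M)^\Gamma$. Let $g\in M(\Q_p)$ be strongly regular elliptic with centralizer $T$. The conjugacy classes in the stable class of $g$ form a torsor under the finite group $\ker(X_\ast(T)_\Gamma\to\pi_1(M)_\Gamma)$, which is dual to $\hat T^\Gamma/Z(\hat M)^\Gamma$. By \cite[Thm 6.5.2]{HKW} for $b=1$, the character of $i_1^\ast T_{V'}i_{1\ast}x$ at $g$ is the sum of the values of the character of $x$ at the translates of $g$ by the weights of $V'$. By \eqref{e:devissage} and Step 2, we may replace $i_{1\ast}$ by $i_{1!}$. So $T_{V'}$ multiplies the $\kappa$-component of $x$ by $\tr(\kappa^{\pm1}|V')$, for $\kappa\in\hat T^\Gamma/Z(\hat M)^\Gamma$. In particular, an elliptically stable $x$ satisfies
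\begin{equation}\label{e:eigen}
T_{V'}x=\dim V'\cdot x\quad\text{in }\bar{\mathsf K}_\C\ .
\end{equation}
There are finitely many tori up to conjugacy, and for faithful $V'$ the eigenvalue $\dim V'$ occurs only for $\kappa=1$. So the operator which averages over elliptic stable classes is a real polynomial in $T_{V'}$.

\emph{Step 4: The centralizer of the parameter.} The action of $\cZ^{\st}(M)$ gives an orthogonal decomposition $\mathsf K=\bigoplus_\varphi\mathsf K_\varphi$, which the Hecke operators respect. Let $\varphi$ be the parameter of $A$, with maximal ideal $\fkm_\varphi$ and reductive centralizer $S\subset\hat M$. By Step 3 we may assume that $x\in\mathsf K_\varphi$.

Let $\mathcal B_V$ be the algebra of $\hat M$-equivariant maps from the scheme of $L$-parameters to $\End(V)$. By the spectral action, \cite[X.1]{FS}, it acts on $T_VA$, and $\tau$ acts as the map $\varphi'\mapsto\varphi'(\tau)$. The action factors through a finite-dimensional quotient $\mathcal B_V/\fkm_\varphi^k$. Evaluation at $\varphi$ maps this quotient onto $\End_S(V)$, because the orbit of $\varphi$ is closed. The kernel is nilpotent by the Cayley--Hamilton theorem. So the simple modules are the spaces $\Hom_S(U,V)$, for $U$ an irreducible representation of $S$ occurring in $V$. Let $L_U[A]\in\mathsf K_\varphi$ be the multiplicity of this module in the class of $T_VA$.

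Comparison of $V$ with $V\oplus V''$ shows that $L_U$ does not depend on $V$. The map $\mathcal B_V\otimes\mathcal B_{V''}\to\mathcal B_{V\otimes V''}$ shows that $U\mapsto L_U$ is an action of the representation ring of $S$ on $\mathsf K_\varphi$. If $V\circ\varphi=\bigoplus_\sigma\sigma\otimes U_\sigma$ under $W_E\times S$, then $L_{V,\sigma}=L_{U_\sigma}$. Therefore
\[
\dim V\cdot\Xi_\tau-z_{V,\tau}\,\Xi_1=\sum_\sigma\tr\sigma(\tau)\;i_1^\ast L_{y_\sigma}[A]\ ,
\]
where $y_\sigma=\dim V\cdot[U_\sigma]-\dim U_\sigma\cdot[V]$.

\emph{Step 5: Positivity.} Let $y=y_\sigma$. Then $yy^\vee$ is a virtual representation of $\bar S=S/Z(\hat M)^\Gamma$ of dimension zero. Let $\mathsf R$ be the complexified representation ring of $\hat M/Z(\hat M)^\Gamma$, with augmentation ideal $\fkm$. The complexified representation ring of $\bar S$ is finite over $\mathsf R$, and its only point above $\fkm$ is the identity of $\bar S$. It follows that $(yy^\vee)^k\in\fkm\,\mathsf R[yy^\vee]$ for some $k$. By \eqref{e:eigen} and Step 2, we get $(L_yL_y^\ast)^kx=0$ in $\bar{\mathsf K}$. Since the pairing is positive definite, $L_y^\ast x=0$. Hence $\lg x,L_y[A]\rg=0$, which is what we had to show.
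\end{proof}

The next lemma says that such elliptic tests suffice.

\begin{lem}\label{l:detect}
Let $\Xi\in\hat R(G)$ be stable. Assume that $\lg x,r_P\Xi\rg=0$ for all parabolic subgroups $P=MN$, including $P=G$, and all elliptically stable $x\in R(M)_\C$. Then $\Xi=0$.
\end{lem}

\begin{proof}
First, $r_P\Xi$ is stable. Let $f\in C_c^\infty(M(\Q_p))$ have vanishing stable orbital integrals, and let $f_k$ be its translate by $t^k$, where $t\in A_M(\Q_p)$ strictly contracts $N$. For large $k$, Casselman's theorem, \cite{Ca}, gives $r_P\Xi(f_k)=\Xi(F_k)$, where $F_k$ is supported on the conjugates of the support of $f_k$ and has the same normalized orbital integrals as $f_k$. So $r_P\Xi(f_k)=0$ for large $k$. This is a finite sum of exponentials in $k$, and so it vanishes for $k=0$.

By Step 3 above, any $x\in R(M)_\C$ is the sum of an elliptically stable element and an element $x'$ whose averages over elliptic stable classes vanish. The Euler--Poincar\'e function of $x'$, \cite[III.4]{ScSt}, represents $\lg x',-\rg$ and has vanishing stable orbital integrals. (If $A_M\neq1$, one separates central characters and cuts off along $M(\Q_p)\to Y$; neither operation affects stability.) So $r_P\Xi$ is orthogonal to all $x$, and each of its Bernstein components is a combination of properly induced representations. By \cite[\S5.5]{BDK}, such a combination is zero if all its proper Jacquet modules are zero. The lemma follows by induction on $M$.
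\end{proof}

\section{Jacquet modules and Schubert cells}\label{s:schubert}

Let $\mu$ be a conjugacy class of minuscule cocharacters of $G$, defined over $E$. Put $V=r_{-\mu}$ and $d=\lg2\rho,\mu\rg$. Let $\Fl$ be the corresponding flag variety, with its map $\BL:[\Fl/G(\Q_p)]\to\Bun_G$, so that
\[
R\Gamma(\Fl,\BL^\ast A)[d](d/2)=i_1^\ast T_VA\ .
\]
Cohomology is taken over $\C_p$. In this section the coefficients are $\cO/\ell^n$, where $\cO$ is the ring of integers of a finite extension of $\Q_\ell$ containing $\sqrt p$.

Let $P=MN$ be a parabolic subgroup, and let $\nu\in X_\ast(A_M)$ have positive weights on $\mathrm{Lie}\,N$. We embed $\Fl$ into $\mathbb P(\wedge^d\mathfrak g)$ by sending a parabolic subalgebra to the determinant of its nilradical. For $a\in\Z$, let $Z_a\subset\Fl$ be the locus of lines contained in the sum of the $\nu$-weight spaces of weights $\geq a$. It is closed and $P$-stable, and $Z_a\setminus Z_{a+1}$ is a disjoint union of open and closed $P$-orbits.

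The fixed points of a maximal torus $T\subset M$ correspond to the conjugates $\mu'\in X_\ast(T)$ of $\mu$, and so to the weight lines of $V$. The $\nu$-weight of the point $\mu'$ is
\[
a(\mu',\nu)=\pm\tfrac12\sum_\alpha\lg\alpha,\mu'\rg\lg\alpha,\nu\rg\ ,
\]
with a fixed sign, where $\alpha$ runs over all roots. Grouping the weight lines according to this number gives a decomposition $V=\bigoplus_aV_a$ under $\hat M\rtimes W_E$. We choose $\nu$ outside finitely many hyperplanes, so that two weights of the same $V_a$ agree on $(Z(\hat M)^\Gamma)^\circ$. Since $Z(\hat M)^\Gamma=Z(\hat G)^\Gamma(Z(\hat M)^\Gamma)^\circ$ by \cite[Lem 1.1]{Ar}, the group $Z(\hat M)^\Gamma$ acts on each $V_a$ by a character.

Consider $\Bun_M\xleftarrow{\mathsf q}\Bun_P\xrightarrow{\mathsf p}\Bun_G$. By \cite{HI}, the dualizing complex of $\mathsf q$ is a shift of the local system given by the modulus character $\delta_P$. Let $\IC$ be its square root given by $\delta_P^{1/2}$, and put $\CT(A)=\mathsf q_!(\mathsf p^\ast A\otimes\IC)$. On the trivial stratum, $\mathsf q_!(-\otimes\IC)$ is the functor $r_P$ on smooth representations of $P(\Q_p)$. The functor $\CT$ preserves ULA objects by \cite[Thm 1.2.1]{HHS}.

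\begin{lem}\label{l:schubert}
There is an $M(\Q_p)\times W_E$-equivariant isomorphism, natural in $A$,
\[
r_PR\Gamma_c(Z_a\setminus Z_{a+1},\BL^\ast A)[d](d/2)\cong i_1^\ast T_{V_a}\CT(A)\ .
\]
\end{lem}

\begin{proof}
The $P$-orbits in $Z_a\setminus Z_{a+1}$ correspond to the irreducible summands $r_{-\mu'}$ of $V_a$ under $\hat M$. We treat one orbit over its field of definition; the lemma then follows by induction to $W_E$.

Let $\cH_M$ be the Hecke stack of $M$ for $\mu'$, of relative dimension $d_M$. Let $\cH_P$ be the stack of modifications of $P$-bundles which have type $\mu$ as modifications of $G$-bundles and type $\mu'$ as modifications of $M$-bundles. Denote the projections by $h_1,h_2$ in both cases. The fiber of $h_1:\cH_P\to\Bun_P$ over the trivial bundle is our orbit. For $i=1,2$ the map
\[
\cH_P\longrightarrow\cH_M\times_{h_i,\Bun_M}\Bun_P
\]
is a fibration whose fibers are $N$-orbits in a flag variety, that is, affine spaces of some dimension $e_i$. The numbers $e_1,e_2$ count the roots in $N$ on which $\mu'$ takes the two nonzero values, so $e_1+e_2=d-d_M$. Computing the dualizing complex of $\cH_P\to\cH_M$ in two ways gives
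\[
h_1^\ast\IC\,[e_1](e_1/2)\cong h_2^\ast\IC\,[e_2](e_2/2)\ .
\]
The passage to square roots is justified because the two pullbacks of $\delta_P^{1/2}$ differ by a power of $|\cdot|^{1/2}$ which does not depend on $n$. By base change and integration over the affine spaces for $i=2$, we obtain
\[
\mathsf q_!(h_{1!}h_2^\ast\mathsf p^\ast A\otimes\IC)[d](d/2)\cong h_{1!}h_2^\ast\CT(A)[m](m/2)\ ,
\]
where $m=d+(e_2-e_1)-2e_2=d_M$. Now restrict to the trivial stratum.
\end{proof}

\section{Cohomology of Shimura varieties: The stable case}\label{s:stable}

In this section we prove Theorem \ref{t:stable}. Let $p$ be the prime below $\fkp$, let $G=\bG_{\Q_p}$ and $V=r_{-\mu}$, and fix $f^p$, stable at $w$. For $\tau\in\Gal(\bar\Q/E)$, define $\Xi_\tau\in\hat R(G)$ by
\[
\Xi_\tau(f_p)=\tr(\tau\times f_pf^p\,|\,H^\ast_\xi)\ .
\]
We use the hypothesis at $w$ in the following form. If a maximal torus $T\subset\bG$ is elliptic at $w$, then Kottwitz's group $\mathfrak K(T/\Q)$ injects into $\mathfrak K(T/\Q_w)$. So the $\kappa$-orbital integrals of $f_w$ vanish for all nontrivial $\kappa\in\mathfrak K(T/\Q)$.

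Write $f$ as a combination of double cosets of a small neat $K$. A fixed point of one of the resulting correspondences on $\Sh_K(\C)$ is given by $(x,y)\in X\times\bG(\A_f)$ and $\gamma\in\bG(\Q)$, with $\gamma x=x$ and $y^{-1}\gamma y$ in the support of $f$. As $\gamma$ is strongly regular, the fixed point is transversal, and $\mu_x$ factors through $T_\gamma$. We call the geometric conjugacy class of $(\gamma,\mu_x)$ the \emph{type} of the fixed point.

\begin{lem}\label{l:special}
Let $\gamma_0\in\bG(\Q)$ be strongly regular and elliptic over $\R$, with centralizer $T$, and let $\mu'\in X_\ast(T)$ be conjugate to $\mu$. The contribution of the fixed points of type $(\gamma_0,\mu')$ to the Lefschetz number of $f$ is the term of $\gamma_0$ in \eqref{e:S}. In particular it does not depend on $\mu'$, and
\[
\Xi_1(f_p)=\dim V\cdot S^{\bG}(f_pf^p,\xi)\ .
\]
\end{lem}

\begin{proof}
The contribution is the sum of $\mathrm{vol}(T(\Q)\backslash T(\A_f))\,O_\gamma(f)\tr\xi(\gamma_0)$ over the $\bG(\Q)$-classes of pairs $(\gamma,x)$ of the given type. The centralizer of a point of $X$ is connected and anisotropic modulo center, so stable conjugacy in it is the same as conjugacy. Hence there is exactly one $\bG(\R)$-class of real pairs of this type. The sum thus runs over the rational classes $\gamma$ in the stable class of $\gamma_0$ which lie in a prescribed $\bG(\R)$-class.

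Fourier inversion on $\mathfrak K(T/\Q)$, as in \cite{La} and \cite[\S9]{Ko86}, turns it into
\[
\mathrm{Tam}(\bG)\,\mathrm{vol}(A_{\bG}(\R)^\circ\backslash T(\R))^{-1}\tr\xi(\gamma_0)\sum_\kappa\kappa(\beta_\infty)\,O^\kappa_{\gamma_0}(f)\ ,
\]
where $\beta_\infty\in H^1(\R,T)$ is the invariant of the prescribed class. Only $\kappa=1$ contributes. Finally, there are $\dim V$ choices of $\mu'$.
\end{proof}

\begin{lem}\label{l:Xistable}
The distribution $\Xi_\tau$ is stable for every $\tau$.
\end{lem}

\begin{proof}
Let $f_p$ have vanishing stable orbital integrals. By the main theorem of \cite{KSZ}, the trace of $f$ times a large power of Frobenius at a good prime is a sum of stable elliptic terms, one for each elliptic endoscopic group. The transfer of $f_w$ to each nonprincipal endoscopic group vanishes, and so does the transfer of $f_p$ to the principal one. So the trace is zero for large powers of Frobenius, hence for all powers. Now apply the Chebotarev density theorem.
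\end{proof}

We need a Lefschetz formula which counts only some of the fixed points.

\begin{lem}\label{l:lefschetz}
Let $Y$ be a proper smooth adic space of dimension $d$ over $\C_p$, and let $\cL$ be a local system of free $\cO/\ell^n$-modules on $Y$. Let $c=(c_1,c_2):Y'\to Y\times Y$ be transversal to the diagonal, with $c_1,c_2$ finite \'etale, and let $u:c_1^\ast\cL\to c_2^\ast\cL$. If $U\subset Y$ is a quasicompact open subset with $c_1(c_2^{-1}(\bar U))\subset U$, then the trace of $u$ on $R\Gamma(U,\cL)$ is the sum of $\tr(u_y)$ over the fixed points $y$ lying over $U$.
\end{lem}

\begin{proof}
By \cite{Hu}, the complex $R\Gamma(U,\cL)=R\Gamma(\bar U,\cL)$ is perfect, with dual $R\Gamma_c(U,\cL^\vee)(d)[2d]$. Let a subscript denote restriction followed by extension by zero. By the K\"unneth formula,
\[
\End(R\Gamma(U,\cL))=H^{2d}(Y\times Y,\cL^\vee_U\boxtimes\cL_{\bar U}(d))\ ,
\]
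and the trace is obtained by restricting to the diagonal and integrating. The kernel of $u$ on $Y$ is a class with coefficients $\cL^\vee\boxtimes\cL(d)$ supported on $c(Y')$. Map it to $\cL^\vee\boxtimes\cL_{\bar U}(d)$. By assumption, $c(Y')$ does not meet the closed set $(Y\setminus U)\times\bar U$. So the class lifts uniquely to a class with the same support and coefficients $\cL^\vee_U\boxtimes\cL_{\bar U}(d)$, and this lift is the kernel of $u$ on $U$. Its restriction to the diagonal is supported at the fixed points over $U$, and near these it agrees with the original class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stable}]
\emph{Step 1: The sheaf on $\Bun_G$.} Fix a small level $K^p$ and an $\cO$-lattice $\cL$ in the local system of $\xi$, and scale $f^p$ so that it acts integrally. Let $\pi:\Sh_{K^p}\to\Fl$ be the Hodge--Tate period map, and put $\cK_n=R\pi_\ast(\cL/\ell^n)$. By \cite[\S1.2]{DHKZ}, the map $\pi$ is the base change along $\BL$ of a map from the Igusa stack to $\Bun_G$, compatibly with the action of $\bG(\A_f^p)$. So $\cK_n=\BL^\ast\cF_n$, where $\cF_n$ is a sheaf on $\Bun_G$ with an action of $f^p$, extended by zero from the image of $\BL$. As in \cite[\S1.4]{DHKZ}, base change gives an equivariant isomorphism
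\[
R\Gamma(\Sh_{K^p},\cL/\ell^n)[d](d/2)=i_1^\ast T_V\cF_n
\]
for $G(\Q_p)\times W_{E_\fkp}$ and $f^p$. The sheaf $\cF_n$ is ULA. Indeed, $\Sh_{K_pK^p}$ is smooth and is proper over $[\Fl/K_p]$, and $[\Fl/K_p]\to\Bun_G$ is cohomologically smooth, so that \cite[IV.2]{FS} applies.

Fix $P=MN$ and $\nu$ as in Section \ref{s:schubert}. The objects $\CT(\cF_n)$ form a compatible system of ULA objects. Hecke operators and the functors $(i_b^\ast-)^K$ commute with limits, so the limit is ULA over $\cO$. Let $A$ be its base change to $\Ql$, and put
\[
\Xi^a_\tau=(-1)^d\,|\tau|^{-d/2}\,[\tau f^p\,|\,i_1^\ast T_{V_a}A]\in\hat R(M)\ .
\]
By Lemma \ref{l:schubert}, the distribution $\Xi_\tau^{\geq a}=\sum_{a'\geq a}\Xi^{a'}_\tau$ is the limit over $n$ of the traces on $r_PR\Gamma(Z_a,\cK_n)$. In particular $r_P\Xi_\tau=\sum_a\Xi^a_\tau$.

\emph{Step 2: The case $\tau=1$.} We claim that
\begin{equation}\label{e:proportion}
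\Xi_1^a=\frac{\dim V_a}{\dim V}\;r_P\Xi_1\ .
\end{equation}
Choose a basis of $\nu$-eigenvectors of $\wedge^d\mathfrak g$, with its maximum norm. Let $\cU\subset\Fl$ be the quasicompact open subset where $\|v_{<a}\|\leq\|v_{\geq a}\|$, and let $t=\nu(p)$. Then $t^{-1}\bar\cU\subset\cU$ and $\bigcap_kt^{-k}\cU=Z_a$. Let $K=K^-K_MK^+$ be a small pro-$p$ subgroup of $G(\Q_p)$ with Iwahori decomposition, where $K^+\subset N(\Q_p)$. It preserves $\cU$. Put $U=\pi^{-1}(\cU)/K$, and write $e_K$ for the idempotent of $K$.

The operator $u=e_Kte_K$ acts on $R\Gamma(U,\cL/\ell^n)=R\Gamma(\cU,\cK_n)^K$. We show that restriction induces an isomorphism
\begin{equation}\label{e:slope}
R\Gamma(\cU,\cK_n)^K[u^{-1}]\cong\bigl(R\Gamma(Z_a,\cK_n)_{N(\Q_p)}\bigr)^{K_M}\ .
\end{equation}
As for any smooth representation of $P(\Q_p)$, the right side is obtained from the $K_MK^+$-invariants by inverting $e_{K^+}t$. Moreover,
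\[
H^i(Z_a,\cK_n)^{K_MK^+}=\varinjlim_kH^i(t^{-k}\cU,\cK_n)^{K\cap t^{-k}Kt^k}\ .
\]
The operator $e_{K^+}t^k$ maps the $k$-th term to $H^i(\cU,\cK_n)^K$, and its composite with restriction is $u^k$. This gives \eqref{e:slope}.

Let $m\in M(\Q_p)$ and $g=t^km$, with $k$ large. Then $g^{-1}\bar\cU\subset\cU$, and $e_Kge_K$ commutes with $u$ and is divisible by a high power of $u$. Some power of $u$ is idempotent, since the endomorphism ring of our complex is finite. By \eqref{e:slope} and Lemma \ref{l:lefschetz}, the number $\delta_P(g)^{1/2}\,\Xi_1^{\geq a}(e_{K_M}ge_{K_M})$ is therefore congruent modulo $\ell^n$ to the contribution of the fixed points in $U$ to the Lefschetz number of $e_Kge_K\cdot f^p$.

We determine these fixed points. Every element of $KgK$ is $K$-conjugate to an element of $K_MgK_M$, cf. \cite{Ca}. So for a fixed point $(x,y,\gamma)$ we may assume that $y_p^{-1}\gamma y_p\in K_MgK_M$. Then $\nu_\gamma=y_p\nu y_p^{-1}$ is a cocharacter of $T_\gamma$. It is determined by $\gamma$, compatibly with stable conjugacy, because $\lg\alpha,\nu_\gamma\rg$ is the integer nearest to $v_p(\alpha(\gamma))/k$ for each root $\alpha$. By functoriality of the Hodge--Tate period map for the torus $T_\gamma$, the point $\pi(x,y)$ is the torus fixed point attached to $y_p^{-1}\mu_xy_p$. It lies in $\cU$ if and only if $a(\mu_x,\nu_\gamma)\geq a$.

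This is a condition on the type alone. For each stable class it holds for $\sum_{a'\geq a}\dim V_{a'}$ of the $\dim V$ types. By Lemma \ref{l:special}, the distributions
\[
\dim V\cdot\Xi_1^{\geq a}\qquad\text{and}\qquad\sum_{a'\geq a}\dim V_{a'}\cdot r_P\Xi_1
\]
agree modulo $\ell^n$ on $e_{K_M}t^kme_{K_M}$ for large $k$. Their values are periodic in $k$ modulo $\ell^n$, because $t$ acts invertibly on \eqref{e:slope}. So they agree for $k=0$. As $n$, $m$ and $K$ are arbitrary, \eqref{e:proportion} follows.

\emph{Step 3: Conclusion.} Let $x\in R(M)_\C$ be elliptically stable. Proposition \ref{p:elliptic} and \eqref{e:proportion} give
\[
\dim V\cdot\lg x,r_P\Xi_\tau\rg=\sum_a|\tau|^{-d/2}\lg x,z_{V_a,\tau}\,r_P\Xi_1\rg=\lg x,r_P(z_{\mu,\tau}\,\Xi_1)\rg\ .
\]
The distribution $\dim V\cdot\Xi_\tau-z_{\mu,\tau}\,\Xi_1$ is stable by Lemma \ref{l:Xistable} and Theorem \ref{t:FS}(ii). By Lemma \ref{l:detect} it is zero. The theorem now follows from the formula for $\Xi_1$ in Lemma \ref{l:special}.
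\end{proof}

\section{A reciprocity law for classical groups}\label{s:reciprocity}

Fix an embedding $\bar\Q\to\bar\Q_p$, an element $\tau_0\in W_{\Q_p}$ and a prime $w\neq p,\ell$. A \emph{local element} consists of a prime $q\neq\ell,w$, an embedding $\bar\Q\to\bar\Q_q$ and an element $\tau\in W_{\Q_q}$. It has an image in $\Gal(\bar\Q/\Q)$. We call a function of local elements \emph{Galois} if, for all local elements with image in some neighborhood of $\tau_0$, it is given by one continuous $\Ql$-valued function on this neighborhood. Galois functions form a ring, and algebraic Hecke characters give examples.

Consider finitely many nonzero quasisplit hermitian, symplectic or even-dimensional quadratic spaces over totally real fields $L_i\neq\Q$. We assume that their isometry groups have compact maximal tori at all real places, and that the quadratic spaces have nontrivial discriminant. Let $\bH_i/\Q$ be the connected group of similitudes with multiplier in $\G_m$. Its adjoint group is $\Q$-simple or trivial. Let $\bH\subset\prod_i\bH_i$ be the subgroup where all multipliers agree.

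\begin{prop}\label{p:reciprocity}
Let $\lambda$ be a conjugacy class of cocharacters of $\bH$ which has weights $0$ and $1$ on the standard representations and is fixed by $\tau_0$. If $f$ is regular elliptic at $w$, then $\tau\mapsto S^{\bH}(z_{\lambda,\tau}\ast f,\xi)$ is Galois.
\end{prop}

\begin{proof}
We first enlarge the group. Choose a CM field $F'$ which contains the $L_i$, the quadratic extensions attached to the hermitian spaces and quadratic planes, and an imaginary quadratic field in which $p$ splits. Let $Z'$ be the torus of elements $z\in F'^\times$ with $z\bar z\in\G_m$. It contains the center $Z_i$ of $\bH_i$, and it is an induced torus over $\Q_p$. Put $\bH_i'=(\bH_i\times Z')/Z_i$ and $\bH'=\prod_i\bH_i'$.

The torus $D=\bH'/\bH$ has the same split rank over $\Q$ and $\R$. So some compact open subgroup of $D(\A_f)$ meets $D(\Q)$ trivially. Extend $f$ to a function $f'$ on $\bH'(\A_f)$ which is supported above this subgroup and regular elliptic at $w$, and extend $\xi$ to $\xi'$. The function $z_{\lambda,\tau}\ast f'$ is supported above the same subgroup, and it restricts to $z_{\lambda,\tau}\ast f$ by \eqref{e:restrict}. Stable orbital integrals for $\bH$ and $\bH'$ are integrals over the same varieties. Hence $S^{\bH'}(z_{\lambda,\tau}\ast f',\xi')$ is a fixed nonzero multiple of our function. Decomposing $f'$ and $\xi'$ into tensor products, we are reduced to the case of a single group $\bH'=\bH_i'$.

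Next, we note that $S^{\bH'}$ can be computed on many inner forms. By \cite[Prop 2.6]{Ko86}, any real inner form of $\bH'$ comes from an inner form $\bG$ over $\Q$ which is isomorphic to $\bH'$ away from $w$ and $\infty$. Replace $f_w$ by a stable function on $\bG(\Q_w)$ with the same stable orbital integrals. A strongly regular class which is elliptic at $w$ and $\infty$ transfers to $\bG$ locally everywhere. It transfers globally because the obstruction lies in $\ker^2(\Q,T_{\mathrm{sc}})$, and this group vanishes when $T_{\mathrm{sc}}$ is anisotropic at $w$. So $S^{\bG}$ and $S^{\bH'}$ are proportional.

Take $\bG$ compact modulo center at infinity. Its trace formula, stabilized as in Lemma \ref{l:special}, gives an expansion
\[
S^{\bH'}(f_wf_\ell f^{w,\ell},\xi)=\sum_\pi a(\pi)\tr\pi(f^{w,\ell})
\]
with $f_w$ and $f_\ell$ fixed. Here $\pi$ runs over irreducible representations of $\bH'(\A_f^{w,\ell})$ whose central characters come from algebraic Hecke characters, and the sum is finite at each level. It suffices to show that $\tau\mapsto z_{\lambda,\tau}(\varphi_{\pi_q})$ is Galois whenever $a(\pi)\neq0$.

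The image of $\lambda$ in the adjoint group is a sum of components indexed by the real places $v$ of $L_i$, and $\tau_0$ permutes them. Choose one $v$ in each cycle on which the components are nonzero, and let $k_v$ be the length of the cycle. The component at $v$ lifts to a cocharacter $\lambda_v$ of $\bH'$ fixed by $\tau_0^{k_v}$, because $X_\ast(Z')$ is a permutation module at $p$. Then
\[
\lambda=\lambda_0+\sum_v\sum_{j=0}^{k_v-1}\tau_0^j\lambda_v
\]
with $\lambda_0$ central. Accordingly $r_{-\lambda}$ is a tensor product, and any $\tau$ near $\tau_0$ permutes the factors in each cycle cyclically. This gives
\[
z_{\lambda,\tau}=z_{\lambda_0,\tau}\prod_vz_{\lambda_v,\tau^{k_v}}\ .
\]
The first factor, evaluated on $\pi$, is an algebraic Hecke character.

For the others, choose $\bG$ so that $\lambda_v$ is the cocharacter of a Shimura datum for $\bG$. This datum is of abelian type by \cite[2.3.10]{De}, since $\lambda_v$ is of half-spin type in the orthogonal case and the derived group is special orthogonal. The group $\bG^{\mathrm{ad}}$ is anisotropic, since it is compact at the real places of $L_i$ other than $v$. For $\tau$ in the Galois group of the reflex field, write the trace of $\tau\times f$ on its cohomology as $\sum_\pi a_\tau(\pi)\tr\pi(f^{w,\ell})$. The coefficient $a_\tau(\pi)$ is continuous in $\tau$. By Theorem \ref{t:stable} and the linear independence of characters, it is a fixed nonzero multiple of $a(\pi)\,z_{\lambda_v,\tau}(\varphi_{\pi_q})$ for every local element $\tau$. So the remaining factors are Galois as well.
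\end{proof}

\section{Counting points}\label{s:count}

Formula \eqref{e:SS} assumes that $B$ is simple and that the integral models are proper. Neither can be arranged when one globalizes general local data. We remove both assumptions for the test functions that we need.

Consider global PEL data in which $B=F$ is a product of totally real and CM fields, acting on a symplectic $\Q$-vector space $\mathbb V$. Let $\bG\subset\GSp(\mathbb V)$ be the group of $F$-linear similitudes, and note that the two groups have the same rank. Let $H_c^\ast$ be the compactly supported cohomology, with constant coefficients, of the tower of moduli spaces over the reflex field $E$. Assume that $f=\prod_vf_v\in C_c^\infty(\bG(\A_f))$ satisfies the following condition:
\begin{itemize}
\item[$(\ast)$] the elements in the support of $f_w$ are regular and elliptic in $\GSp(\mathbb V)$.
\end{itemize}
For an elliptic endoscopic triple, write $f^{\bH}_\infty$ for the function $f_\xi^{\bH}$ of \cite[\S3.3]{SS} with $\xi$ trivial.

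\begin{prop}\label{p:count}
Let $q\neq\ell,w$ be a prime at which the data satisfy the assumptions of \cite{Sch}. Let $f_q$ be supported on $\bG(\Z_q)$, and let $\tau$ be an element of positive degree in the Weil group of $E$ at a place above $q$. Then
\[
\tr(\tau\times f\,|\,H_c^\ast)=|\pi_0(Z(\hat\bG)^\Gamma)|\sum_{(\gamma_0,\kappa)}SO_{\gamma_{\bH}}(f^{\bH,q}f^{\bH}_{\tau,f_q}f^{\bH}_\infty)\ .
\]
Here $\gamma_0$ runs over the regular stable classes in $\bG(\Q)$ which are elliptic over $\R$, with centralizer $T$, and $\kappa$ runs over $\hat T^\Gamma/Z(\hat\bG)^\Gamma$. The pair $(\bH,\gamma_{\bH})$ is any preimage of $(\gamma_0,\kappa)$ under the map of \cite[Lem 4.2]{SS}.
\end{prop}

\begin{proof}
By Lan and Stroh, \cite[\S\S5.2, 6.4]{LS}, one can compute $H_c^\ast$ as the compactly supported cohomology of the nearby cycles on the special fiber $Y$. We check that the boundary does not contribute to the Lefschetz formula.

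The scheme $Y$ and the Hecke correspondence of an element $g$ are finite over their analogues for $\GSp(\mathbb V)$, at a small level $K'$. Compactify them compatibly over the minimal compactifications of the Siegel moduli spaces. A boundary point of the Siegel tower determines a nonzero isotropic subspace of $\mathbb V\otimes\Q_w$, equivariantly for the Hecke action and invariantly under Frobenius. A fixed point on the boundary would therefore give an element of $K'_wg_wK'_w$ preserving such a subspace. For small $K'_w$ this contradicts $(\ast)$.

So all fixed points are interior. The Hecke correspondence is \'etale, so its twist by any positive power of Frobenius is contracting, and the local terms are the naive ones by \cite[Thm 2.1.3]{Va}. They are evaluated and grouped into isogeny classes in \cite[\S\S5--7]{Sch}. This part of the argument uses Serre--Tate theory and the description of an isogeny class by lattices, and needs neither properness nor simplicity of $B$. The result is
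\[
\sum_{(A,\iota,\lambda)}\mathrm{vol}(I(\Q)\backslash I(\A_f))\,O_\gamma(f^q)\,TO_{\delta\sigma}(\phi_{\tau,f_q})\ .
\]
The sum is over isogeny classes of polarized virtual abelian varieties with $F$-action, in the sense of \cite{Ko92}, and $I$ is the automorphism group. Applying \cite[\S14]{Ko92} to each simple factor of $F$, we attach to each term a Kottwitz triple $(\gamma_0;\gamma,\delta)$ for $\bG$.

It remains to count the isogeny classes with a given triple for which the orbital integrals are nonzero. By $(\ast)$, the element $\gamma_0$ is regular in $\GSp(\mathbb V)$. Hence $F\subset\Q[\gamma_0]$, and $\gamma_0$ has the same centralizer $T\cong I$ in $\bG$ and in $\GSp(\mathbb V)$. The action $\iota$ is thus given by polynomials in Frobenius which are determined by $\gamma_0$. Forgetting $\iota$ is then a bijection onto the set of isogeny classes $(A,\lambda)$ with the same triple for $\GSp(\mathbb V)$. By the Siegel case of \cite[\S\S15, 17, 18]{Ko92}, there are $|\ker^1(\Q,T)|$ of those if the product of the local invariants is trivial on $\hat T^\Gamma$, and none otherwise. The local invariants are defined in terms of $T$, so they are the same for the two groups.

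We detect this condition by summing over $\kappa$. Ono's formula gives
\[
|\ker^1(\Q,T)|\cdot\mathrm{Tam}(T)\cdot|\hat T^\Gamma/Z(\hat\bG)^\Gamma|^{-1}=|\pi_0(Z(\hat\bG)^\Gamma)|\ .
\]
The remaining term for each $(\gamma_0,\kappa)$ is the one which is identified with a stable orbital integral in \cite[\S4]{SS}.
\end{proof}

\section{The transfers of $\phi_{\tau,h}$: Reductions}\label{s:reductions}

We return to the local situation of Theorem \ref{t:main}, and put
\[
d^{\bH}=f^{\bH}_{\tau,h}-z_\tau^{\bH}\ast h^{\bH}\ .
\]
By Theorem \ref{t:FS}(ii), its stable orbital integrals do not depend on the choice of the transfers. We have to show that they vanish, and it is enough to do so at strongly $\bG$-regular elements.

The EL case is \cite[Cor 8.6]{SS}, since Fargues--Scholze parameters for $\GL_n$ are the usual semisimple ones, \cite[Thm I.9.6]{FS}. So we assume that the data are of PEL type, and denote the multiplier by $c$. By Morita equivalence we may assume that $B=F$. Multiplication of $s$ by an element of $Z(\hat\bG)$ scales both terms of $d^{\bH}$ equally, so we may assume that $s\in Z(\hat\bH)^\Gamma$. By \cite[\S3.2]{SS}, we then have
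\begin{equation}\label{e:transfer}
SO_{\gamma_{\bH}}(f^{\bH}_{\tau,h})=\sum_\delta\lg\alpha(\gamma_0;\delta),s\rg^{-1}\Delta_p(\gamma_{\bH},\gamma_0)\,TO_{\delta\sigma}(\phi_{\tau,h})\ ,
\end{equation}
where $\Delta_p$ is the transfer factor which defines $h^{\bH}$. A change of the extension of $\eta$ to $L$-groups multiplies $\Delta_p$ by a character of $\bH(\Q_p)$, and translates $z_\tau^{\bH}$ by the same character. It thus multiplies $d^{\bH}$ by this character, and we may choose the extension freely.

\begin{lem}\label{l:reduce-elliptic}
It suffices to prove Theorem \ref{t:main} for elliptic triples.
\end{lem}

\begin{proof}
Let $Z^\circ=(Z(\hat\bH)^\Gamma)^\circ$, and choose $s_0\in sZ^\circ$ with centralizer of maximal dimension. It defines an elliptic triple $(\bH_0,s_0,\eta_0)$ which has $\bH$ as a Levi subgroup. We may take $\eta=\eta_0|_{{}^L\bH}$. Define $d^{\bH}$ by the same formulas with $s_0$ in place of $s$. By parabolic descent of transfer factors and Theorem \ref{t:FS}(i), it has the same stable orbital integrals as the constant term of $d^{\bH_0}$.

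It remains to pass from $s_0$ to $s=s_0z$. The valuations of the rational characters define a map $v:\bH(\Q_p)\to X^\ast(Z^\circ)$. Each term of \eqref{e:transfer} has $v(\gamma_{\bH})=r\beta$, where $\beta=\alpha(\gamma_0;\delta)|_{Z^\circ}$, and it gets multiplied by $\beta(z)^{-1}$. On the other hand, consider the part of $r_{-\mu}$ on which $Z^\circ$ acts by a character $\beta$. Its contribution to $z_\tau^{\bH}$ also gets multiplied by $\beta(z)^{-1}$. By compatibility with unramified twists, this contribution is a distribution supported on $v^{-1}(r\beta)$. We may take $h^{\bH}$ to be supported on $v^{-1}(0)$. So each stable orbital integral of $d^{\bH}$ is only multiplied by a scalar.
\end{proof}

A \emph{split factor} consists of PEL data with algebra $\Q_p$ or $\Q_p\times\Q_p$ and group $\bG'$, together with a split endoscopic triple $(\bH',s',\eta')$, where $\eta'$ is the obvious embedding. Adding it to our data gives new data, with groups $\bG^+\subset\bG\times\bG'$ and $\bH^+\subset\bH\times\bH'$ defined by equality of the multipliers.

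\begin{lem}\label{l:reduce-split}
If Theorem \ref{t:main} holds for $\bH^+$, then it holds for $\bH$.
\end{lem}

\begin{proof}
Let $h'$ be the characteristic function of $\bG'(\Z_p)$. The deformation spaces for the split factor without level structure are open balls, also for $p=2$. So $\phi_{\tau,h'}$ is Kottwitz's spherical function, and the proof of \cite[Lem 7.3]{SS} shows that its transfer is $z_\tau^{\bH'}\ast h'^{\bH'}$. Let $h^+$ be the restriction of $h\otimes h'$. The relevant deformation spaces are products, so $\phi_{\tau,h^+}$ is the restriction of $\phi_{\tau,h}\otimes\phi_{\tau,h'}$.

Restriction commutes with transfer for these functions. For ordinary transfer this holds because the stable orbits are the same. A stable twisted orbit in the product is fibered over $\Z_{p^r}^\times/\Z_p^\times$, which has volume one, and the fiber over $1$ is the stable twisted orbit in $\bG^+$. The integrand is invariant under $\bG'(\Z_{p^r})$, which acts transitively on the base. Together with \eqref{e:restrict}, this gives
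\[
SO_{(\gamma,\gamma')}(d^{\bH^+})=SO_\gamma(d^{\bH})\cdot SO_{\gamma'}(z_\tau^{\bH'}\ast h'^{\bH'})\ .
\]
The first factor vanishes unless $v_p(c(\gamma))=-r$. In that case, choose a regular $\gamma'\in\mu'(p)^{-r}T'(\Z_p)$ with $c(\gamma')=c(\gamma)$, where $T'$ is a split maximal torus. The second factor is then nonzero, by the Satake isomorphism.
\end{proof}

\section{The transfers of $\phi_{\tau,h}$: Proofs}\label{s:proof}

Let $(\bH,s,\eta)$ be an elliptic triple. We describe it in terms of the simple factors $F_i/F_{0,i}$ of the data. After multiplication by an element of $Z(\hat\bG)^\Gamma$, the image of $s$ in the dual torus of the $i$-th isometry group is $(1^{a_i},(-1)^{b_i})$. The corresponding factor of $\bH^1=\ker(c)$ is $U(a_i)\times U(b_i)$ in type A, and $\mathrm{Sp}(2a_i)\times\mathrm{SO}(2b_i)$ in type C. If $F_i=F_{0,i}\times F_{0,i}$, then $b_i=0$. Let $\Delta_i\in F_{0,i}^\times$ be a discriminant of $F_i/F_{0,i}$ in type A, and of the quadratic space in type C. Let $J$ be the set of indices $i$ with $b_i$ odd in type A, or $b_i>0$ in type C.

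Conversely, such data define a triple with $s\in Z(\hat\bH)^\Gamma$ if and only if
\begin{equation}\label{e:square}
\prod_{i\in J}N(\Delta_i)\ \text{ is a square,}
\end{equation}
where $N$ is the norm to the ground field. To see this, let $\lambda$ be a cocharacter with weights $0$ and $1$ and $c\circ\lambda=\mathrm{id}$. The element $s$ is fixed by $\sigma\in\Gamma$ if and only if $\lg\sigma\lambda-\lambda,s\rg=1$. This number is the sign of $\sigma$ as a permutation of the weights of the standard representations of the factors $U(b_i)$ and $\mathrm{SO}(2b_i)$. That sign is the quadratic character attached to the product in \eqref{e:square}. The same criterion holds over $\Q$.

For each $i$ with $[F_{0,i}:\Q_p]$ odd, we add a split factor with the same type and the same $(a_i,b_i)$, and replace $(F_{0,i},\Delta_i)$ by $(F_{0,i}\times\Q_p,(\Delta_i,1))$. This is allowed by Lemma \ref{l:reduce-split}. Now each $F_{0,i}$ is an \'etale algebra of even degree $m_i$. Fix an odd prime $w\neq p,\ell$.

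\begin{lem}\label{l:globalize}
Let $c_0\in\Q_{>0}$ be a square in $\Q_w$ and a multiplier of $\bH(\Q_p)$. Then the local data and the triple come by localization from global data as in Section \ref{s:count} and a global elliptic triple $(\bH,s,\eta)$ with $s\in Z(\hat\bH)^\Gamma$, such that:
\begin{enumerate}
\item[(a)] the totally real fields $L_i$ of the data are different from $\Q$, and $\bG$ is quasisplit away from $w$ and $\infty$;
\item[(b)] $\bH^1$ has anisotropic maximal tori over $\R$ and over $\Q_w$, and its orthogonal factors have nontrivial discriminant at $w$;
\item[(c)] $c_0$ is a multiplier of $\bH(\Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $c_i=c_0$ if $a_i$ or $b_i$ is odd in type A, or if $b_i>0$ in type C. Put $c_i=1$ otherwise. Locally and globally, $c_0$ is a multiplier of $\bH$ if and only if each $c_i$ is a norm from the quadratic algebra defined by $\Delta_i$.

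We look for monic polynomials $P_i\in\Q[X]$ of degree $m_i$, and put $L_i=\Q[X]/P_i$ and $\Delta_i=X^2-4c_i\in L_i$. Then $c_i$ is a norm from $L_i[\sqrt{\Delta_i}]$. We impose the following local conditions.
\begin{itemize}
\item At $p$, the pair $(L_i,\Delta_i)$ is the given one, up to squares.
\item At $\infty$, the algebra $L_i$ is totally real. At all real places $\Delta_i$ is negative in type A, and has sign $(-1)^{b_i}$ in type C.
\item At $w$, the algebra $L_i$ is a totally ramified field, and $\Delta_i$ is a nonsquare unit, up to squares.
\end{itemize}
These conditions on $P_i$ are open. They can be met locally: in each case $c_i$ is a norm from the prescribed quadratic algebra, and we take for $X$ the trace of a generic element of norm $c_i$. Condition \eqref{e:square} holds at $p$ by assumption, and at $w$ and $\infty$ because the $m_i$ are even.

For $i\in J$ we have $c_i=c_0$, and $N(\Delta_i)$ is the norm of $\beta_i=P_i(2\sqrt{c_0})$ from the quadratic algebra $\Q[\sqrt{c_0}]$. As $m_i\geq2$, the two coordinates of $\beta_i$ can be taken among the affine coordinates of $P_i$. So the variety of tuples $((P_i),y)$ with $N(\prod_{i\in J}\beta_i)=y^2\neq0$ is smooth and rational if $J\neq\emptyset$. Weak approximation on this variety, or on affine space if $J=\emptyset$, gives polynomials which satisfy the local conditions and \eqref{e:square}.

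The $L_i$ are fields by the condition at $w$. In type C, take the symplectic space over $L_i$ of the given dimension. In type A, take a skew-hermitian space over $L_i(\sqrt{\Delta_i})$ with the given localization at $p$ and the signatures prescribed by $\mu$, quasisplit at the finite places not above $w$. Such a space exists because its invariant at the inert place above $w$ is free. The $\Delta_i$ define the global triple, and (a)--(c) hold by construction.
\end{proof}

\begin{lem}\label{l:galois}
Let $(\bH,s,\eta)$ be an elliptic triple for global PEL data, with $\bH$ as in Section \ref{s:reciprocity}. Let $\tau_0$ fix $\mu$, and let $f^{\bH}\in C_c^\infty(\bH(\A_f))$ be regular elliptic at $w$. Then
\[
\tau\longmapsto\sum_{\gamma}SO_\gamma\bigl((z_\tau^{\bH}\ast f^{\bH})\,f^{\bH}_\infty\bigr)
\]
is Galois, where $\gamma$ runs over the stable classes in $\bH(\Q)$.
\end{lem}

\begin{proof}
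The restriction of $r_{-\mu}$ to $\hat\bH$ is a sum of distinct representations $r_{-\lambda}$, where each $\lambda$ has weights $0$ and $1$ on the standard representations. Under the Weil group of the field of definition of $\lambda$, the corresponding summand of $(r_{-\mu}\circ\eta)|\cdot|^{-\lg\rho,\mu\rg}$ is $r_{-\lambda}|\cdot|^{-\lg\rho_{\bH},\lambda\rg}\otimes\chi_\lambda$ for a Hecke character $\chi_\lambda$. So for $\tau$ near $\tau_0$,
\[
z_\tau^{\bH}=\sum_{\lambda=\tau_0\lambda}\lambda(s)\,\chi_\lambda(\tau)\,z_{\lambda,\tau}\ .
\]

The function $f_\infty^{\bH}$ is a linear combination of averaged pseudocoefficients for discrete parameters $\varphi_{\bH}$ such that $\eta\varphi_{\bH}$ is the discrete parameter of trivial weight. An elliptic maximal torus of $\bH(\R)$ is the product of a compact connected torus and $\R_{>0}$. Hence $\varphi_{\bH}=\varphi_{\xi_{\bH}}\otimes|c|^{-t}$ for an algebraic representation $\xi_{\bH}$ and some $t\in\C$. The stable orbital integrals of the pseudocoefficient are a constant multiple of the archimedean factor in \eqref{e:S} for $\xi_{\bH}\otimes c^t$. By the product formula for $c(\gamma)$ and compatibility with twists, our function is a linear combination of the functions
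\[
\chi_\lambda(\tau)\,|\tau|^t\cdot S^{\bH}\bigl(z_{\lambda,\tau}\ast(f^{\bH}|c|^{-t}),\xi_{\bH}\bigr)\ .
\]
The second factor is Galois by Proposition \ref{p:reciprocity}.

It remains to see that $\chi_\lambda|\cdot|^t$ is algebraic. At each archimedean place, the restrictions to $\C^\times$ of
\[
(r_{-\mu}\circ\eta\varphi_{\bH})\,|\cdot|^{-\lg\rho,\mu\rg}\qquad\text{and}\qquad(r_{-\lambda}\circ\varphi_{\xi_{\bH}})\,|\cdot|^{-\lg\rho_{\bH},\lambda\rg}
\]
have integral exponents. The twist of the second by $\chi_\lambda|\cdot|^t$ is a summand of the first, and this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $\tau_0$ for the given element of the Weil group. Suppose that $SO_{\gamma_p}(d^{\bH})\neq0$ for a strongly $\bG$-regular $\gamma_p\in\bH(\Q_p)$. This is an open condition, so we may assume that $c_0=c(\gamma_p)$ is a positive rational number which is a square at $w$. Choose global data by Lemma \ref{l:globalize}.

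\emph{Step 1: The global element.} The group $\bH^1$ is a rational variety, by the Cayley transform, and so satisfies weak approximation. By (b) and (c), we find $\gamma_{\bH}\in\bH(\Q)$ with multiplier $c_0$ and $SO_{\gamma_{\bH}}(d^{\bH})\neq0$, which is elliptic at $w$ and $\infty$ and has distinct eigenvalues in the standard representation. By (a), it transfers to $\bG$ locally everywhere. It therefore transfers to some $\gamma_0\in\bG(\Q)$, as in the proof of Proposition \ref{p:reciprocity}. Let $T$ be the centralizer of $\gamma_0$, and let $\kappa\in\hat T^\Gamma/Z(\hat\bG)^\Gamma$ be the image of $s$.

\emph{Step 2: The test function.} Put $f_p=h$. Let $\omega\subset T(\Q_w)$ be a small compact open neighborhood of $\gamma_0$, containing no two distinct stably conjugate elements. Choose $f_w$ supported on the stable classes of $\omega$, such that its $\kappa$-orbital integrals on $\omega$ are nonzero and its $\kappa'$-orbital integrals vanish for all other $\kappa'\in\mathfrak K(T/\Q_w)$. Then $(\ast)$ holds. At the remaining primes choose $f_v$ with $O^\kappa_{\gamma_0}(f_v)\neq0$, equal to the unit of the spherical Hecke algebra outside a finite set $\Sigma$.

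Consider the triples $\bH'$ which contribute to Proposition \ref{p:count}, for $q=p$ or $q\notin\Sigma$. They are unramified outside $\Sigma$, because the ordinary and twisted transfers of spherical functions to ramified endoscopic groups vanish, \cite[Prop 7.5]{Ko86}, \cite[\S7]{Ko90}. So they lie in a finite set which does not depend on $q$. They have elliptic maximal tori over $\R$, and by the choice of $f_w$ they are isomorphic to $\bH$ over $\Q_w$. By (a) and (b), they are all of the form considered in Section \ref{s:reciprocity}.

The outer automorphism group of each triple acts freely on the strongly $\bG$-regular stable classes in $\bH'(\Q_w)$. We take $f_w^{\bH'}$ to be a transfer with regular elliptic support, and cut it off to an open and closed fundamental domain for this action. For $\bH'=\bH$ we choose the domain to contain $\gamma_{\bH}$. Every pair that contributes to Proposition \ref{p:count} now has exactly one preimage in the chosen domains. So the sum there becomes a sum over $\bH'$ and over all stable classes $\gamma$ in $\bH'(\Q)$.

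\emph{Step 3: Chebotarev.} We claim that
\begin{equation}\label{e:global}
\tr(\tau\times f\,|\,H_c^\ast)=|\pi_0(Z(\hat\bG)^\Gamma)|\sum_{\bH'}\sum_\gamma SO_\gamma\bigl((z_\tau^{\bH'}\ast f^{\bH'})\,f_\infty^{\bH'}\bigr)
\end{equation}
for $\tau=\tau_0$. The left side is continuous on $\Gal(\bar\Q/E)$, and the right side is Galois by Lemma \ref{l:galois}. If $\tau$ is a geometric Frobenius element at a large prime $q$, the identity follows from Proposition \ref{p:count} and the unramified case, \cite[Lem 7.3]{SS}. These elements are dense in a neighborhood of $\tau_0$, which proves the claim.

\emph{Step 4: Isolating one term.} Compare \eqref{e:global} with Proposition \ref{p:count} for $q=p$. We obtain
\[
\sum_{\bH'}\sum_\gamma SO_\gamma(d^{\bH'})\,SO_\gamma(f^{\bH',p}f_\infty^{\bH'})=0\ .
\]
The sum is finite. Shrinking $\omega$, and restricting $f_w$ accordingly, introduces no new terms. It eventually removes all terms whose class in $\bG$ is not the stable class of $\gamma_0$. For the remaining terms the character in $\hat T^\Gamma/Z(\hat\bG)^\Gamma$ is $\kappa$, because this group injects into $\mathfrak K(T/\Q_w)$. So only $(\bH,\gamma_{\bH})$ is left. Its factors at the finite places away from $p$ are nonzero by the choice of $f$. Its factor at infinity is nonzero by the formula in \cite[\S3.3]{SS}. Hence $SO_{\gamma_{\bH}}(d^{\bH})=0$, contrary to Step 1.
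\end{proof}

\section{Cohomology of Shimura varieties: Applications}\label{s:applications}

Corollary \ref{c:trace} follows by inserting Theorem \ref{t:main} into \eqref{e:SS}.

\begin{proof}[Proof of Corollary \ref{c:zeta}]
By \cite[Thm 5.1]{SS}, we have
\[
N\tr(\tau\times hf^p\,|\,H^\ast_\xi)=\tr(f^{\bG}_{\tau,h}f^p\,|\,H^\ast_\xi)\ ,
\]
where $N$ is the integer for which $H^\ast_\xi=N\sum a(\pi_f)\pi_f$ as a virtual representation of $\bG(\A_f)$, cf. \cite[\S9]{SS}. By Theorem \ref{t:main} we may take $f^{\bG}_{\tau,h}=z_{\mu,\tau}\ast h$. So the two sides of the first identity have the same traces for $\tau$ of positive degree, and hence for all $\tau$. The formula for the zeta function follows by taking $K$-invariants for trivial $\xi$.
\end{proof}

\begin{rem}
Scholze and Shin ask in \cite[Question 7.5]{SS} whether the members of an $A$-packet are linearly independent on a special maximal compact subgroup. This would help to recover the action of $\bG(\Q_p)$ from that of $\bG(\Z_p)$. Granting the classification of Arthur and M\oe glin for odd orthogonal groups, which is not used elsewhere in this paper, the answer is negative.

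Let $\chi$ be the unramified quadratic character, and let $\sigma\cong\sigma\otimes\chi$ be an irreducible two-dimensional symplectic representation of the Weil group. Let $S_2$ be the standard representation of the Deligne $\mathrm{SL}_2$. The discrete parameter $S_2\oplus\chi S_2\oplus\sigma$ of the split group $\mathrm{SO}(7)$ is invariant under twisting by $\chi$. Let $\pi$ be the member of its packet with signs $(+,-,-)$. The $\GL_1$-exponent $|\cdot|^{1/2}$ occurs in a Jacquet module of $\pi$ along $\GL_1\times\mathrm{SO}(5)$, and $\chi|\cdot|^{1/2}$ does not. So the twist of $\pi$ by $\chi$, through the spinor norm, is a different member of the same packet. It has the same restriction to $\mathrm{SO}(7,\Z_p)$ as $\pi$.

On the other hand, Theorem \ref{t:stable} and the proof of \eqref{e:global} allow arbitrary Hecke operators at $p$.
\end{rem}

\begin{thebibliography}{DHKZ}

\bibitem[Ar]{Ar} J. Arthur, \emph{On the transfer of distributions: weighted orbital integrals}, Duke Math. J. 99 (1999).

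\bibitem[BDK]{BDK} J. Bernstein, P. Deligne and D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[BM]{BM} A. Bertoloni Meli, \emph{An averaging formula for the cohomology of PEL-type Rapoport--Zink spaces}, preprint, 2021.

\bibitem[BMY]{BMY} A. Bertoloni Meli and A. Youcis, \emph{The Scholze--Shin conjecture for unramified unitary groups I}, preprint.

\bibitem[BP]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[Ca]{Ca} W. Casselman, \emph{Characters and Jacquet modules}, Math. Ann. 230 (1977).

\bibitem[CH]{CH} J. Chi and T. Haines, \emph{On the cohomology of simple Shimura varieties with non quasi-split local groups}, arXiv:2501.12127.

\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

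\bibitem[De]{De} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, part 2 (1979).

\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fu]{Fu} C. Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.

\bibitem[Hai]{Hai} T. Haines, \emph{The stable Bernstein center and test functions for Shimura varieties}, arXiv:1304.6293.

\bibitem[HHS]{HHS} L. Hamann, D. Hansen and P. Scholze, \emph{Geometric Eisenstein series I: Finiteness theorems}, arXiv:2409.07363.

\bibitem[HI]{HI} L. Hamann and N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.

\bibitem[Han]{Han} D. Hansen, \emph{Excursion operators and the stable Bernstein center}, preprint, 2026.

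\bibitem[HKW]{HKW} D. Hansen, T. Kaletha and J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem[Hu]{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Ka]{Ka} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[KV]{KV} D. Kazhdan and Y. Varshavsky, \emph{Endoscopic decomposition of elliptic Fargues--Scholze $L$-packets}, arXiv:2503.00621.

\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin and Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.

\bibitem[Ko86]{Ko86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

\bibitem[Ko90]{Ko90} R. Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

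\bibitem[Ko92]{Ko92} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[KS]{KS} A. Kret and S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023).

\bibitem[LS]{LS} K.-W. Lan and B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018), 80--119.

\bibitem[La]{La} R. Langlands, \emph{Les d\'ebuts d'une formule des traces stable}, Publ. Math. Univ. Paris VII 13, 1983.

\bibitem[Mi]{Mi} Y. Mieda, \emph{Lefschetz trace formula for open adic spaces}, J. Reine Angew. Math. 694 (2014).

\bibitem[ScSt]{ScSt} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

\bibitem[Sch]{Sch} P. Scholze, \emph{The Langlands--Kottwitz method and deformation spaces of $p$-divisible groups}, J. Amer. Math. Soc. 26 (2013), 227--259.

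\bibitem[SS]{SS} P. Scholze and S. W. Shin, \emph{On the cohomology of compact unitary group Shimura varieties at ramified split places}, J. Amer. Math. Soc. 26 (2013), 261--294. Numbering as in arXiv:1110.0232.

\bibitem[Va]{Va} Y. Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007).

\end{thebibliography}
\end{document}
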